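\documentclass[1p,12pt]{elsarticle}
\usepackage{amsmath,amssymb}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newdefinition{definition}[theorem]{Definition}
\newdefinition{remark}[theorem]{Remark}
\newdefinition{example}{Example}
\newproof{proof}{Proof}

\begin{document}
\begin{frontmatter}
\title{Feng-Rao codes near the Singleton bound are algebraic geometric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Feng-Rao bound and the Feng-Rao decoding algorithm need only bases with
many well-behaving pairs. We show that near the Singleton bound such bases
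always come from a curve. Let an $[n,k]$ code over $\F_q$ have designed
distance $d$, put $\gamma=n+1-k-d$, and assume that $\gamma+1$ is at most a
small absolute constant times $\min\{k,d\}$. Then, after deleting
$O(\gamma+1)$ coordinates, the code is a subcode of codimension $O(\gamma+1)$
of an algebraic geometric code from a curve of genus at most $\gamma$. The same
holds for codes with an error-correcting pair. Consequently, for large square
$q$ the Tsfasman-Vl\u{a}du\c{t}-Zink bound is optimal for all these codes up to
a term $O(1/q)$, away from the extreme rates. This includes order domain codes
of any transcendence degree. The proof rests on a Freiman theorem for
componentwise products, which also gives an approximate form of a conjecture of
Eisenbud and Harris in Castelnuovo theory.
\end{abstract}
\end{frontmatter}

\section{Introduction}

Feng and Rao \cite{FR1} decoded algebraic geometric codes up to half their
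designed distance by majority voting. It soon became clear that neither their
bound nor their algorithm uses much geometry. The method was extended to affine
variety codes \cite{FR2}, to order domains \cite{HLP} and to arbitrary linear
codes equipped with suitable bases \cite{AG,GT}. Geil, Matsumoto and Ruano
\cite{GMR} proved that the bounds for primary and for dual codes are
equivalent, and thereby decoded any linear code for which well-behaving pairs
are known. Pellikaan's error-correcting pairs \cite{P1,P2} are a parallel
abstraction. Some such extra structure appears to be needed, as decoding general
linear codes below half the minimum distance is NP-hard under randomized
reductions \cite{KL}.

One hope behind this generality was to find better codes than curves can
provide. Curves give codes of rate $R$ and relative designed distance $\delta$
with $R+\delta=1-1/A(q)$, where $A(q)$ is Ihara's constant. One has
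$A(q)\le\sqrt q-1$ \cite{DV}, with equality for square $q$ \cite{TVZ}. That is a
limitation of curves. For arbitrary codes the Plotkin bound only forces a gap of
order $1/q$ to the Singleton bound. It is therefore natural to ask whether order
domains of higher transcendence degree, or bases with no supporting algebra at
all, can do substantially better. More fundamentally, one would like to know
which codes the method applies to.

The following is known. Firstly, every linear code comes from some curve
\cite{PSW}, but the genus is too large for this to say anything about designed
distances. Secondly, MDS codes with an error-correcting pair of full strength
are, apart from boundary cases, generalized Reed-Solomon codes \cite{MCP}; the
underlying analogue of Vosper's theorem is due to Mirandola and Z\'emor
\cite{MZ}. This is the case of genus zero. Thirdly, Couvreur and Z\'emor
\cite{CZ} proved the analogue of Freiman's $3k-4$ theorem proposed in
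\cite{BCZ}. It concerns subspaces of a field, so a function field is given from
the start, whereas a code provides only finitely many points. For finite sets of
points the question belongs to Castelnuovo theory, where the relevant conjecture
of Eisenbud and Harris \cite{EH} has, to our knowledge, been established only
for the first few values of the genus (see \cite{Pe}). Finally, San-Jos\'e
\cite{SJ} showed that the combinatorial footprint bound cannot certify
asymptotically good codes.

We answer both questions for codes whose designed Singleton defect is a small
constant fraction of the dimension and of the distance. From the componentwise
products alone we construct a curve, of genus at most the defect, that carries
the code. A Drinfeld-Vl\u{a}du\c{t} bound for the whole Feng-Rao method follows.
The absolute constant in our results is large and we do not optimize it, so the
asymptotic statement has content only for large alphabets.

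Section~\ref{sec2} states the results. Section~\ref{sec3} collects facts on
componentwise products. The curve is constructed in Section~\ref{sec4} from a
code of small dimension, and larger codes are placed on it in
Section~\ref{sec5}. Section~\ref{sec6} completes the proof of the structure
theorem. Section~\ref{sec7} applies it to the Feng-Rao bound and to
error-correcting pairs, and Section~\ref{sec8} to Castelnuovo theory.

\section{The general linear code formulation}\label{sec2}

Let $\F$ be a perfect field with algebraic closure $\K$. A code is a subspace of
$\F^n$ or $\K^n$, and we extend scalars to $\K$ without comment. We write
$\ast$ for the componentwise product, $V\ast W$ for the span of the products
$v\ast w$, and $V^j$ for the $j$th power. For a set $S$ of coordinates, $V_S$ is
the restriction of $V$ to $S$, $r_V(S)=\dim V_S$, and $V(-S)$ is the subcode of
words vanishing on $S$. The set $S$ is \emph{independent} for $V$ if
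$r_V(S)=|S|$.

\begin{definition}
Let $\{b_i\}$, $\{u_j\}$, $\{w_l\}$ be ordered bases of $\K^n$. For $y\neq0$ let
$\bar\rho(y)$ be the largest $l$ such that $w_l$ occurs in $y$, and put
$\bar\rho(0)=0$. Let $\bar\sigma(i)$ be the number of $l\geq1$ for which some
$j$ satisfies
\[
\bar\rho(b_i\ast u_j)=l,\qquad \bar\rho(b_{i'}\ast u_j)<l\ \text{ for all }i'<i .
\]
We call $d$ a \emph{Feng-Rao designed distance} of $C\subseteq\F_q^n$ if, for
some bases and some set $I$, we have
$C\subseteq\operatorname{span}\{b_i\mid i\in I\}$ and $\bar\sigma(i)\ge d$ for
all $i\in I$.
\end{definition}

Then $d(C)\ge d$. This is the bound for one-way well-behaving pairs \cite{GT},
with three bases and with field extensions allowed. It contains the bound for
well-behaving pairs, the order bound, and, by \cite[Sec.~3]{GMR}, the
corresponding bounds for dual codes.

\begin{definition}
A \emph{$t$-error-correcting pair} for $C\subseteq\F_q^n$ consists of
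$A,B\subseteq\K^n$ with $A\ast B\subseteq C^\perp$, $\dim A>t$,
$d(B^\perp)>t$ and $d(A)+d(C)>n$.
\end{definition}

Such a pair corrects $t$ errors, and $d(C)\ge2t+1$ \cite{P1,P2}. Below, a curve
over $\F$ is smooth, projective and geometrically irreducible, and
$C_{\cL}(D,G)$ is the usual evaluation code.

\begin{theorem}\label{main}
There is an absolute constant $\kappa\geq1$ with the following property. Let $C$
be an $[n,k]$ code over $\F_q$. Let $d$ be a Feng-Rao designed distance of $C$,
or let $d=2t+1$ where $C$ has a $t$-error-correcting pair. Put
$\gamma=n+1-k-d$ and assume $\min\{k,d\}\ge\kappa(\gamma+1)$. Then there are a
curve $X$ over $\F_q$ of genus
\[
g\le\gamma ,
\]
a set $T$ of at least $n-\kappa(\gamma+1)$ coordinates, distinct rational points
$P_i$, $i\in T$, and a divisor $G$ with $\deg G\le k+\kappa(\gamma+1)$, such
that
\[
C_T\subseteq C_{\cL}(D,G),\qquad D=\textstyle\sum_{i\in T}P_i .
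\]
\end{theorem}

\begin{example}
For a one-point code of genus $g$ the Goppa bound is a Feng-Rao designed
distance \cite{AG}, and it gives $\gamma=g$ when $2g-2<\deg G<n$. Passing to a
subcode of codimension one, or repeating a coordinate, preserves the designed
distance and raises $\gamma$ by one. So the inclusion cannot be replaced by an
equality, and some coordinates must be discarded.
\end{example}

\begin{corollary}\label{asym}
Consider codes over $\F_q$ with $n\to\infty$, $k/n\to R>0$ and
$d/n\to\delta>0$, where $d$ is a Feng-Rao designed distance or comes from an
error-correcting pair. Then
\[
R+\delta\le1-\min\Bigl\{\frac1{A(q)+\kappa},\ \frac{\min\{R,\delta\}}{\kappa}\Bigr\}.
\]
In particular, if $R,\delta\ge\kappa/\sqrt q$, then
$R+\delta\le 1-1/(\sqrt q-1+\kappa)$.
\end{corollary}

For square $q$ one-point codes reach $R+\delta=1-1/(\sqrt q-1)$, so the two
bounds differ by $O(1/q)$.

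Theorem~\ref{main} follows from a statement about three codes. The
\emph{defect} of a code $V$ of dimension $v$ is the maximum of $v-r_V(S)$ over
all $S$ with $|S|=v$. It vanishes exactly for MDS codes.

\begin{theorem}\label{triple}
There is an absolute constant $\kappa_0$ with the following property. Let
$\gamma\ge1$ be an integer. Let $A,B\subseteq\K^n$ and $C\subseteq\F^n$ have
dimensions $a,b,k\ge\kappa_0\gamma$ and defects at most $\gamma$. Assume
\[
A\ast B\subseteq C^\perp,\qquad a+b+k\ge n-\gamma .
\]
Then $C_T\subseteq C_{\cL}(D,G)$ for a curve over $\F$ of genus
$g\le\kappa_0\gamma$, where $|T|\ge n-\kappa_0\gamma$, $D$ is a sum of distinct
rational points and $\deg G\le k+\kappa_0\gamma$. If moreover $C$ has no zero
coordinate and $d(C)>\kappa_0\gamma$, then $g\le n+1-a-b-k$.
\end{theorem}

\section{Componentwise products}\label{sec3}

In Sections~\ref{sec3} to \ref{sec6} we work over $\K$ with three scales
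\[
\gamma,\qquad\Gamma=\lambda\gamma,\qquad s=\lambda\Gamma ,
\]
where $\lambda$ is a large integer. Constants implied by $O(\cdot)$ never depend
on $\lambda$. When a hypothesis contains such constants, those in the conclusion
may depend on them. We write $y\gg y'$ if $y/y'$ exceeds a sufficiently large
constant. Each lemma is used a bounded number of times. We can therefore fix an
absolute $\lambda$ with $s\gg\Gamma\gg\gamma$ throughout, and then choose
$\kappa_0\gg\lambda^3$.

A non-zero coordinate functional of $V$ is a point of $\PP(V^*)$, which we call
a \emph{column}. Deleting coordinates replaces $\PP(V^*)$ by the span of the
remaining columns. By B\'ezout's theorem this span contains every irreducible
curve that passes through more of these columns than its degree. A \emph{unit}
is a word with no zero entry. A code with no zero coordinate is spanned by
units.

\begin{definition}
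Let $v>e$. A code $V$ is \emph{$(v,e)$-spread} if
$r_V(S)\ge\min\{|S|,v\}-e$ for all $S$.
\end{definition}

A code of dimension $v$ and defect $e<v$ is $(v,e)$-spread. The property passes
to restrictions, and to subcodes of codimension $c$ with $e+c$ in place of $e$.
In a $(v,e)$-spread code, a set of rank $r<v-e$ has at most $r+e$ elements. If
$v\ge2e+2$, then at most $e$ coordinates are zero and at most $e$ repeat an
earlier column.

The first lemma is a rough form of Kneser's theorem for codes \cite{MZ}.

\begin{lemma}\label{growth}
If $V\subseteq\K^n$ is $(v,e)$-spread and $W$ has no zero coordinate, then
\[
\dim V\ast W\ge\min\{n,v+\dim W\}-2e-1 .
\]
The product of a $(v,e)$-spread and a $(w,e)$-spread code is
$(v+w,O(e+1))$-spread.
\end{lemma}
\begin{proof}
Let $w_0\in W$ be a unit. If $v>n$, use $w_0\ast V$. Otherwise choose $S'$
independent for $W$, of size $r=\min\{\dim W,n-v\}$. In its complement choose
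$S$ independent for $V$, of size $v-e-1$. The common zeros of $V(-S)$ have rank
$|S|$, so at most $e$ of them lie outside $S$. For general $z\in V(-S)$ the
space $z\ast W$ therefore has dimension at least $r-e$, and it vanishes on $S$.
As $w_0\ast V$ has rank $|S|$ on $S$, the inequality follows. For the last
statement apply it to each restriction, after deleting at most $e$ zero
coordinates.
\qed\end{proof}

The next lemma lets us turn approximate inclusions into exact ones. Its first
step is the maximal rank argument of Flanders \cite{Fl}.

\begin{lemma}\label{ann}
Let $U,H_0,H_1,H_2$ be finite-dimensional spaces with bilinear maps
$U\times H_0\to H_1$ and $U\times H_1\to H_2$ satisfying $u(u'h)=u'(uh)$. Then
there is $U'\subseteq U$ of codimension at most $\dim H_1$ with $U'U'H_0=0$.
\end{lemma}
\begin{proof}
Choose $h\in H_0$ with $\dim Uh$ maximal, and let $U'=\{u\mid uh=0\}$. Let
$u\in U'$ and $h'\in H_0$. For $c\neq0$ the space $U(h+ch')$ contains $uh'$. If
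$uh'\notin Uh$, it would have larger dimension than $Uh$ for general $c$. Hence
$uh'\in Uh$. For $u'\in U'$ we get $u'(uh')\in u'(Uh)=U(u'h)=0$.
\qed\end{proof}

The following Pl\"unnecke inequality adapts the method of Petridis \cite{Pet};
see \cite{Le} for a version in fields.

\begin{lemma}\label{plun}
Let $U,V\subseteq\K^n$ have no zero coordinate, and be $(s,O(\gamma))$-spread
and $(v,O(\gamma))$-spread respectively. Assume
\[
\dim V\le v+O(\gamma),\quad\dim U\ast V\le v+s+O(\gamma),\quad
v\gg\lambda s,\quad n-v\gg s .
\]
Then $\dim U^j\ast V\le v+js+O(\Gamma)$ and $\dim U^j\le js+O(\Gamma)$ for
$j\le14$.
\end{lemma}
\begin{proof}
Put $\partial W=\dim U\ast W-\dim W\geq0$ and
$\Phi(W)=\partial W-\lambda^{-1}\dim W$. Let $V_0$ minimize $\Phi$ among the
subspaces of $V$. Since $\Phi(V)<-s$, we have $\dim V_0>s$. As $V$ is spread,
$V_0$ has at most $\dim V-\dim V_0+O(\gamma)$ zero coordinates.
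Lemma~\ref{growth}, applied on its support, gives
$\partial V_0\ge s-O(\gamma)$. Now $\Phi(V_0)\le\Phi(V)$ yields
\[
\partial V_0\le\partial V\le s+O(\gamma),\qquad\dim V-\dim V_0=O(\Gamma).
\]

The function $\Phi$ is submodular and invariant under multiplication by units.
For a unit $y$ and any $W$, minimality gives
$\Phi(W\cap y\ast V_0)\ge\Phi(y\ast V_0)$, and so
$\Phi(W+y\ast V_0)\le\Phi(W)$. Since $U^j$ is spanned by units,
$\Phi(U^j\ast V_0)\le\Phi(V_0)$. For $d_j=\dim U^j\ast V_0$ this says
\[
d_{j+1}-d_j\le s+O(\gamma)+(d_j-d_0)/\lambda .
\]
Hence $d_j\le v+js+O(\Gamma)$ for $j\le16$.

Apply Lemma~\ref{ann} to $H_i=(U^i\ast V)/(U^i\ast V_0)$, where
$\dim H_1=O(\Gamma)$. We get $U'$ of codimension $O(\Gamma)$ with
$U'^2\ast U^j\ast V\subseteq U^{j+2}\ast V_0$. The code $U'^2$ is
$(2s,O(\Gamma))$-spread, so Lemma~\ref{growth} gives the first bound. The second
follows from the first by Lemma~\ref{growth} applied to $V$ and $U^j$.
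\qed\end{proof}

\section{Constructing a supporting curve}\label{sec4}

In this section $U\subseteq\K^n$ satisfies the following condition.
\begin{itemize}
\item[(H)] $U$ is $(s,O(\Gamma))$-spread, has $n\gg s$ distinct columns, and
$\dim U^j\le js+O(\Gamma)$ for $j\le14$.
\end{itemize}
Write $R_j=U^j$. By Lemma~\ref{growth}, $R_j$ is $(js,O(\Gamma))$-spread, and so
$\dim R_j=js+O(\Gamma)$.

We shall represent the words of $U$ by commuting matrices over a polynomial
ring, in the spirit of Mourrain's commutation criterion \cite{Mo}. The dimension
counts hold only up to $O(\Gamma)$, and Lemma~\ref{ann} removes the error.

\begin{proposition}\label{exist}
Some irreducible curve in $\PP(U^*)$ of degree at most $16s$ contains at least
$200s$ columns.
\end{proposition}
\begin{proof}
\emph{A pencil.} As in the proof of Lemma~\ref{growth}, some $u_0\in U$ vanishes
on a set $S$ of $s-O(\Gamma)$ coordinates and has fewer than $s$ zeros. Let
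$u_1\in U$ be a unit. Then $u_1\ast R_j$ has rank $s-O(\Gamma)$ on $S$, while
$u_0\ast R_j$ vanishes on $S$. Hence
\[
\dim(u_0\ast R_j+u_1\ast R_j)\ge(j+1)s-O(\Gamma),\qquad 1\le j\le13 .
\]
By semicontinuity this holds for a general pair $u_0,u_1$. Scale the coordinates
so that this pair is $1,x$. The entries of $x$ are distinct. Put
$R_{j,m}=R_j+x\ast R_j+\cdots+x^m\ast R_j$. By induction on $m$, the space
$R_{j,m}$ has codimension $O(\Gamma)$ in $R_{j+m}$ for $j\geq1$, $j+m\le14$.

Let $\tau$ be an indeterminate, and let $\operatorname{ev}:R_j[\tau]\to\K^n$
substitute $x$ for $\tau$. Let $N_{j,m}$ be its kernel on polynomials of degree
at most $m$. Then $\dim N_{4,m}=3ms+O(\Gamma)$ for $m\le10$. In particular the
coefficients of $\tau^5$ in $N_{4,5}$ form a space of dimension $3s+O(\Gamma)$.
Multiplying by $\tau,\dots,\tau^5$ we get
$\dim\K[\tau]_{\le5}N_{4,5}\ge30s-O(\Gamma)$. So this space has codimension
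$O(\Gamma)$ in $N_{4,10}$.

\emph{Commuting operators.} Apply Lemma~\ref{ann} to the two systems
\[
H_i=R_{6+i}/R_{1+i,5}\qquad\text{and}\qquad
H_i=N_{3+i,10}/\K[\tau]_{\le5}N_{3+i,5}.
\]
In both, $\dim H_1=O(\Gamma)$. Let $u$ be a general element of the intersection
of the two subspaces obtained. It has $O(\Gamma)$ zeros, and
\begin{equation}\label{exact}
u^2\ast R_6\subseteq R_{3,5},\qquad u^2\ast N_{3,10}\subseteq\K[\tau]N_{5,5}.
\end{equation}
Choose a linear map $\theta:R_6\to R_3[\tau]_{\le5}$ with
$\operatorname{ev}\theta(r)=u^2\ast r$, and extend it $\K[\tau]$-linearly. For
$h\in U$ define an endomorphism of the free module $R_3[\tau]$ by
\[
\Theta_h(f)=\theta(h\ast u^2\ast f).
\]
It is linear in $h$, its matrix has entries of degree at most $5$, and
\begin{equation}\label{eigen}
\operatorname{ev}\Theta_h(f)=u^4\ast h\ast\operatorname{ev}f .
\end{equation}
Let $N=\K[\tau]N_{3,10}$. By (\ref{exact}),
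$h\ast u^2\ast N\subseteq\K[\tau]N_{6,5}$, and $\theta$ maps $N_{6,5}$ into
$N_{3,10}$. So $N$ is invariant under every $\Theta_h$. By (\ref{eigen}) each
commutator $[\Theta_h,\Theta_{h'}]$ maps $R_3$ into $N_{3,10}$. Therefore the
$\Theta_h$ commute on $R_3[\tau]/N$, and on its quotient $M$ by the torsion
submodule. They generate a commutative, finite, torsion-free
$\K[\tau]$-algebra $E\subseteq\operatorname{End}(M)$.

\emph{The columns.} The torsion of $R_3[\tau]/N$ is killed by a non-zero minor
$p(\tau)$ of a generating matrix of $N$, and $\deg p\le10\dim R_3$. All but
$O(s)$ coordinates $i$ satisfy $p(x_i)\ne0$ and $u_i\neq0$. For these, the $i$th
coordinate of $\operatorname{ev}$ is a non-zero functional on $M$. By
(\ref{eigen}) it defines a homomorphism $E\to\K$ with
$\Theta_h\mapsto u_i^4h_i$.

Let $F_\nu$ be the function fields of the irreducible components of
$\operatorname{Spec}E$. They are finite over $\K(\tau)$, and
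$\sum_\nu[F_\nu:\K(\tau)]\le\operatorname{rank}M\le\dim R_3$. The image of
$\Theta_h$ in $F_\nu$ is an eigenvalue of a matrix with entries of degree at
most $5$. Its pole divisor is thus at most five times that of $\tau$. So
$h\mapsto\Theta_h$, unless it vanishes in $F_\nu$, maps the component to a point
or a curve $Y_\nu\subseteq\PP(U^*)$ of degree at most
$e_\nu=5[F_\nu:\K(\tau)]$. We have $\sum e_\nu\le16s$, and the $Y_\nu$ contain
all but $O(s)$ columns.

Each $Y_\nu$ spans a vector space of dimension at most $2e_\nu$. Divide those
with $e_\nu\le s/8$ into $O(1)$ groups, each with $\sum e_\nu\le s/4$. Since $U$
is spread, a group contains at most $s$ columns. At most $128$ of the $Y_\nu$
remain, and as $n\gg s$ one of them contains $200s$ columns.
\qed\end{proof}

To control this curve we need some facts on linear systems. The \emph{degree} of
a space of sections on a curve is the degree of the line bundle it generates.
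Part (b) below is a weak form of the theorem in \cite{CZ}; we include the short
proof.

\begin{lemma}\label{curves}
Let $X$ be a curve of genus $g$ over $\K$ and let $\Delta\ge0$. Let $V,V'$ be
spaces of sections of dimensions $v,v'>3\Delta+4$ and degrees $e,e'$.
\begin{itemize}
\item[(a)] If $e\le v+\Delta$, then $g\le e+1-v$, the map $X\to\PP(V^*)$ is
birational onto its image, and at most $\Delta+1$ points have more than one
preimage.
\item[(b)] If the ratios of elements of $V$ generate $\K(X)$ and
$\dim V^2\le2v+\Delta$, then $e\le v+\Delta$.
\item[(c)] If $e\le e'$, $e\le v+\Delta$ and $e'\le v'+\Delta$, then
$\dim VV'\ge v'+e\ge v+v'-1+g$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The bundle is non-special by Clifford's theorem, so $v\le e+1-g$. The image
has degree at least $v-1>e/2$, so the map is birational. If $\mu=\Delta+2$
points had several preimages, the sections vanishing at them would form a space
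of dimension at least $v-\mu$ and degree at most $e-2\mu$. This forces
$\mu\le\Delta+1$, a contradiction.

For (b) and (c), regard the sections as functions, with $1,x\in V$ a general
pencil. Then $[\K(X):\K(x)]=e$. Let a bar denote the $\K(x)$-span. For a space
of sections $W$, the dimension of $\overline W$ is the rank of $W$ on a general
fibre of $x$. Hence
\[
\dim\overline V=v-1,\qquad\dim\overline{V'}\ge v'-(e'-e+1),\qquad
\dim\overline{VV'}\le\dim VV'-v' ,
\]
where the middle inequality is for (c).

(b) Here $\K(X)/\K(x)$ is separable. Kneser's theorem for separable extensions
\cite{HLX} gives $\dim\overline{V^2}\ge2\dim\overline V-\dim H$, where $H$ is
the field stabilizing $\overline{V^2}$. As $\dim\overline{V^2}\le v+\Delta$, we
get $\dim H>\frac12\dim\overline{V^2}$. So $\overline{V^2}$ is one-dimensional
over $H$. It contains $1$ and $V$, hence equals $H=\K(X)$, and
$e\le v+\Delta$.

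(c) We have $\dim\overline V+\dim\overline{V'}>e$. For any non-zero
$\K(x)$-linear functional $\psi$ on $\K(X)$ the pairing $\psi(yz)$ is
non-degenerate, so it cannot vanish on $\overline V\times\overline{V'}$. Thus
$\dim\overline{VV'}=e$. The last inequality is (a).
\qed\end{proof}

\begin{proposition}\label{rich}
The curve $Y$ of Proposition~\ref{exist} is unique, and it contains all but
$O(\Gamma)$ columns. Its normalization $X$ has genus $O(\Gamma)$, and the
pull-back $\cL$ of $\cO(1)$ has degree $s+O(\Gamma)$.

Let $T$ index the columns on $Y$, and choose $P_i\in X$ above column $i$. Let
$\Lambda_j\subseteq\K^T$ be the evaluation of $H^0(\cL^j)$ at the $P_i$, with
the fibres trivialized by the columns. There is $U'\subseteq U$ of codimension
$O(\Gamma)$ with
\begin{equation}\label{complete}
(U^j)_T\subseteq\Lambda_j,\qquad
(U'^2)_T\ast\Lambda_j\subseteq(U^{j+2})_T\qquad(1\le j\le3).
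\end{equation}
\end{proposition}
\begin{proof}
By B\'ezout's theorem, a form of degree $j\le8$ vanishing on all columns
vanishes on $Y$. So there are multiplicative maps
$\varphi_j:R_j\to H^0(\cL^j)$ for $j\le8$. The image of $U$ has dimension
$s'=s+O(\Gamma)$, because $Y$ contains $s$ columns. Lemma~\ref{curves}(b) and
(a) give $\deg\cL=s+O(\Gamma)$ and $g=O(\Gamma)$. Comparing orders of vanishing
at a point shows $\dim\varphi_j(R_j)\ge j(s'-1)+1$. Hence the kernel and the
cokernel of each $\varphi_j$ have dimension $O(\Gamma)$. Lemma~\ref{ann} now
gives $U'$ of codimension $O(\Gamma)$ with
\[
U'^2\ast\ker\varphi_6=0,\qquad
\varphi_1(U')^2\,H^0(\cL^j)\subseteq\varphi_{j+2}(R_{j+2})\quad(j\le3).
\]
Evaluating at the $P_i$ gives (\ref{complete}).

Let $p\in U^*$ be a zero of all sextics that vanish on $Y$, and assume
$p(u)\ne0$ for some $u\in U'$. We claim that $p$ lies on $Y$. It defines a
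multiplicative functional on the spaces $\varphi_j(R_j)$, $j\le6$. Extend it to
$H^0(\cL)$ by
\[
\tilde p(f)=p\bigl(\varphi_1(u)^2f\bigr)/p(u)^2 .
\]
A relation $\sum f_mf_m'=0$, multiplied by $\varphi_1(u)^4$, becomes a relation
in $\varphi_6(R_6)$. Therefore $\sum\tilde p(f_m)\tilde p(f_m')=0$. A curve
embedded by a complete linear system of degree at least $2g+2$ is the
intersection of the quadrics containing it \cite{SD,Fu}. So $\tilde p$ is a
point of $X$, which proves the claim.

Since $U'^2\ast\ker\varphi_6=0$, the claim applies to every column on which $U'$
does not vanish. These are all but $O(\Gamma)$. If $Y'$ is a second curve as in
Proposition~\ref{exist}, it therefore shares more than $96s$ columns with $Y$,
and so lies on all sextics containing $Y$. As $U'$ does not vanish on $Y'$, the
claim gives $Y'=Y$.
\qed\end{proof}

\section{Placing larger codes on the curve}\label{sec5}

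\begin{proposition}\label{place}
Let $U,V$ be as in Lemma~\ref{plun}, and let $U$ have distinct columns, so that
(H) holds. With $X$ and $P_i$ as in Proposition~\ref{rich}, there is a morphism
$X\to\PP(V^*)$ of degree $v+O(\Gamma)$ that sends $P_i$ to the $i$th column of
$V$ for all but $O(\Gamma)$ coordinates $i$.
\end{proposition}
\begin{proof}
Restrict all codes to $T$ and put $e=\deg\cL$. For $1\le j\le3$ the code
$\Lambda_j\ast V$ contains $U^j\ast V$, so it is $(v+js,O(\Gamma))$-spread. Its
product with $U'^2$ lies in $U^{j+2}\ast V$ by (\ref{complete}).
Lemmas~\ref{growth} and \ref{plun} therefore give
\[
\dim\Lambda_j\ast V=v+js+O(\Gamma).
\]
Let $\cK$ be the kernel of the surjection
$V\otimes\cO_X\to\bigoplus_{i\in T}\K_{P_i}$ that takes the $i$th coordinate at
$P_i$. Since $H^1(\cL^j)=0$,
\begin{equation}\label{h1}
h^1(\cK\otimes\cL^j)=|T|-\dim\Lambda_j\ast V .
\end{equation}
The Harder-Narasimhan filtration \cite{HN} provides a subbundle
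$\cK'\subseteq\cK$ with all slopes at least $-2e$, such that $\cF=\cK/\cK'$ has
all slopes less than $-2e$. Then $H^0(\cF\otimes\cL^j)=0$ for $j\le2$. Also
$H^1(\cK'\otimes\cL^3)=0$, because $e>2g-2$. The number
$h^1(\cK'\otimes\cL^j)$ does not increase with $j$. By (\ref{h1}) and the
Riemann-Roch theorem,
\[
s+O(\Gamma)=h^1(\cK\otimes\cL)-h^1(\cK\otimes\cL^2)\ge
h^1(\cF\otimes\cL)-h^1(\cF\otimes\cL^2)=e\operatorname{rank}\cF .
\]
So $\cF$ has rank at most one. On the other hand
\[
h^1(\cF\otimes\cL^3)=h^1(\cK\otimes\cL^3)=|T|-v-3s+O(\Gamma)>g .
\]
Thus $\cF$ is a line bundle, $\cF\otimes\cL^3$ has negative degree, and
Riemann-Roch gives $\deg\cF=v-|T|+O(\Gamma)$.

The sheaf $\cQ=(V\otimes\cO_X)/\cK'$ is an extension of $\bigoplus\K_{P_i}$ by
$\cF$. The $P_i$ are distinct, so its torsion is $\bigoplus_{i\in Z}\K_{P_i}$
for some $Z\subseteq T$. Since $H^1(\cK'\otimes\cL^3)=0$, every section of
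$\cQ\otimes\cL^3$ comes from $V\otimes H^0(\cL^3)$. Hence $\Lambda_3\ast V$
contains all words supported on $Z$. This code is $(v+3s,O(\Gamma))$-spread, of
dimension $v+3s+O(\Gamma)$, and $|T|-v\gg s$. It follows that $|Z|=O(\Gamma)$.

The quotient of $\cQ$ by its torsion is a line bundle of degree $v+O(\Gamma)$
generated by $V$. For $i\notin Z$ its fibre at $P_i$ is the $i$th coordinate. It
defines the required morphism.
\qed\end{proof}

\begin{lemma}\label{glue}
Let $V$ be $(v,O(\Gamma))$-spread, with $\dim V\le v+O(\Gamma)$ and $v\gg s$.
Let $Y,Y'\subseteq\PP(V^*)$ be irreducible curves of degree at most
$v+O(\Gamma)$. If they share a set $T$ of distinct columns with $|T|-v\gg s$,
then $Y=Y'$.
\end{lemma}
\begin{proof}
Replace $V$ by $V_T$. Let $I$ be an information set, and let $S\subseteq I$ omit
$s$ of its elements. Put $U=V(-S)$, restricted to $T\setminus S$. Projection
from the columns in $S$ maps $Y$ and $Y'$ to curves of degree at most
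$s+O(\Gamma)$ in $\PP(U^*)$. Both projections are birational by
Lemma~\ref{curves}(a), and both images contain all non-zero columns of $U$. In
particular $U$ satisfies (H) after deleting $O(\Gamma)$ coordinates. By
Proposition~\ref{rich} the images coincide.

So $Y$ and $Y'$ have the same normalization $X$. By Lemma~\ref{curves}(a), for
all but $O(\Gamma)$ indices $i\in T\setminus S$ the same point $P_i\in X$ lies
above column $i$ in both curves.

Let $c_1,c_2,\dots$ be the systematic basis of $V$ with respect to $I$. The two
maps $X\to\PP(V^*)$ turn $c_l/c_1$ into two rational functions on $X$. Both have
degree $O(\Gamma)$, as $c_l$ and $c_1$ have $|I|-2$ common zeros. They agree at
the common points $P_i$ where $c_1$ is non-zero, and there are at least
$|T|-v-O(\Gamma)$ of these. So the functions are equal for every $l$, and the
two maps coincide.
\qed\end{proof}

\section{Proof of Theorem~\ref{triple}}\label{sec6}

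The condition $A\ast B\subseteq C^\perp$ is symmetric in the three codes. Let
$V_1,V_2,V_3$ be these codes in any order, with dimensions $v_1,v_2,v_3$. By
Lemma~\ref{growth} and the hypothesis, $v_1+v_2+v_3=n+O(\gamma)$.

\emph{Windows.} Let $S$ be any set of $v_1-s$ coordinates. Restrict
$U=V_1(-S)$, $V_2$ and $V_3$ to its complement $S^c$, which has size
$v_2+v_3+s+O(\gamma)$. Then $U$ is $(s,\gamma)$-spread, of dimension at most
$s+\gamma$. Since $U\ast V_2$ is orthogonal to $V_3$ on $S^c$, we have
$\dim U\ast V_2\le v_2+s+O(\gamma)$, and likewise for $V_3$. After deleting
$O(\gamma)$ coordinates, Proposition~\ref{place} applies to $(U,V_2)$ and to
$(U,V_3)$. We obtain a curve $X_S$ with morphisms to $\PP(U^*)$, $\PP(V_2^*)$
and $\PP(V_3^*)$. Their degrees are $s+O(\Gamma)$, $v_2+O(\Gamma)$ and
$v_3+O(\Gamma)$. For all but $O(\Gamma)$ indices $i\in S^c$, all three send
$P_i$ to the $i$th column.

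\emph{All coordinates.} Fix $V_2$ and label the other codes so that
$v_1\le v_3$. Take disjoint sets $S_1,S_3$ of size $v_1-s$, and let $S_2$
consist of half of each. The complements of $S_1\cup S_2$ and of $S_2\cup S_3$
have size at least $v_2+v_3/2-\gamma$. By Lemma~\ref{glue} the three windows
give the same curve $Y(V_2)\subseteq\PP(V_2^*)$. It has degree at most
$v_2+O(\Gamma)$. As $S_1^c\cup S_3^c$ is everything, it contains all but
$O(\Gamma)$ columns.

\emph{Descent.} The columns of $C$ are $\F$-rational. By Lemma~\ref{glue},
$Y(C)$ equals each of its Galois conjugates, and so is defined over $\F$. Let
$X$ be its normalization. By Lemma~\ref{curves}(a) the genus $g$ of $X$ is
$O(\Gamma)$. Moreover, outside $O(\Gamma)$ coordinates the columns are distinct
and have a single preimage $P_i$, which is then rational. Let $T$ be the set of
these coordinates.

The columns trivialize the pull-back of $\cO(1)$ at the $P_i$. By weak
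approximation this bundle has a rational section over $\F$ with value $1$ at
every $P_i$. Its divisor $G$ satisfies $\deg G\le k+O(\Gamma)$ and
$C_T\subseteq C_{\cL}(D,G)$. Since $\Gamma=\lambda\gamma$, the first assertion
is proved.

\emph{The genus.} Now assume that $C$ has no zero coordinate and that
$d(C)>\kappa_0\gamma$. Take a window $S$ with $V_1=C$. Projecting $Y(C)$ from
the columns in $S$ gives a curve of degree at most $s+O(\Gamma)$ through almost
all columns of $U$. The projection is birational by Lemma~\ref{curves}(a), so
Proposition~\ref{rich} shows that $X_S=X$ over $\K$. Thus $A$ and $B$ map to
spaces of sections on $X$, of degrees at most $a+O(\Gamma)$ and $b+O(\Gamma)$.
These sections reproduce the words on a set $T_0$ of $a+b+s-O(\Gamma)$
coordinates.

Let $Z$ be the set of coordinates whose column is not on $Y(A)$, or not on
$Y(B)$. Then $|Z|=O(\Gamma)<d(C)$. By B\'ezout's theorem, a word of $A$ or $B$
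vanishing on $T_0$ is supported on $Z$. Let $B_0$ be the subcode of $B$
supported on $Z$. The spaces of sections given by $A(-Z)$ and by $B$ then have
dimensions $a-r_A(Z)$ and at least $b-\dim B_0$. Their product has degree less
than $|T_0|$, so evaluation is injective on it. Lemma~\ref{curves}(c) gives
\[
\dim A(-Z)\ast B\ge a+b-r_A(Z)-\dim B_0-1+g .
\]
For a unit $c\in C$ the spaces $A_Z$ and $c\ast B_0$ are orthogonal, so
$r_A(Z)+\dim B_0\le|Z|$. Finally, $C^\perp$ surjects onto $\K^Z$ because
$d(C)>|Z|$, and the kernel contains $A(-Z)\ast B$. Therefore
\[
n-k\ge|Z|+\dim A(-Z)\ast B\ge a+b-1+g .
\]
This completes the proof. \qed

\section{Well-behaving pairs and error-correcting pairs}\label{sec7}

\noindent\emph{Proof of Theorem~\ref{main}.}
In both cases $d(C)\ge d$. So any $k+\gamma$ coordinates have rank $k$, and $C$
has defect at most $\gamma$. We shall find $A,B$ with $A\ast B\subseteq C^\perp$
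and $a+b=d$, of dimension at least $\lfloor\min\{k,d\}/2\rfloor$ and defect at
most $3\gamma+3$. Theorem~\ref{triple}, with $3\gamma+3$ in place of $\gamma$,
then gives the result, because $n+1-a-b-k=\gamma$.

\emph{Well-behaving pairs.} Let $i$ be the largest index such that $b_i$ occurs
in a word of $C$, and let $\psi(c)$ be the coefficient of $b_i$ in $c$. Take $d$
values $l_1<\dots<l_d$ counted by $\bar\sigma(i)$. Let $y_p$ be the vector $u_j$
belonging to $l_p$, and let $z_p$ be the vector dual to $w_{l_p}$. For every
$c\in C$ the matrix
\begin{equation}\label{tri}
\bigl(\langle c,\,y_p\ast z_r\rangle\bigr)_{1\le p,r\le d}
\end{equation}
vanishes for $p<r$, and its diagonal entries are fixed non-zero multiples of
$\psi(c)$. Deleting the zero coordinates of $C$ preserves this and lowers $n$
and $\gamma$ equally. So assume there are none. Put
\[
a=\lfloor\min\{k,d\}/2\rfloor,\quad A=\operatorname{span}\{y_1,\dots,y_a\},\quad
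B=\operatorname{span}\{z_{a+1},\dots,z_d\}.
\]
Then $A\ast B\subseteq C^\perp$. The dimensions are $a$ and $b=d-a$, as
(\ref{tri}) is invertible when $\psi(c)\neq0$.

Let $S,S'$ be disjoint sets of sizes $a,b$. Put $\alpha(S)=a-r_A(S)$ and
$\beta(S')=b-r_B(S')$. We claim that
\begin{equation}\label{ab}
|\alpha(S)-\beta(S')|\le\gamma+1 .
\end{equation}
The other $k-1+\gamma$ coordinates contain $k-2$ that are independent for
$\ker\psi$. Choose $c\in C$ with $\psi(c)=1$ vanishing on these. Its support $J$
has at most $\gamma+1$ elements outside $S\cup S'$. Since (\ref{tri}) is
invertible, $A(-S)$ injects into $\K^{J\setminus S}$, and there it is orthogonal
to $c\ast B$. Hence
\[
\alpha(S)+r_B(S')-|S'\setminus J|\le\alpha(S)+r_B(J\setminus S)\le|J\setminus S|
\le|S'\cap J|+\gamma+1 .
\]
This says $\alpha(S)\le\beta(S')+\gamma+1$, and (\ref{ab}) follows by symmetry.

Let $S_0$ be an information set of $A$. As $a\le n-d$, for any $S$ there is an
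$S'$ disjoint from $S\cup S_0$. Applying (\ref{ab}) twice gives
$\alpha(S)\le2\gamma+2$. One more application gives $\beta(S')\le3\gamma+3$ for
every $S'$.

\emph{Error-correcting pairs.} Again delete the zero coordinates of $C$. This
preserves the pair, since $d(A)>n-d(C)\ge k-1\ge\gamma$. Replace $A$ by a
subspace of dimension $t+1$. Replace $B$ by a general subspace of dimension $t$,
which is MDS. Let $|S|=t+1$, and suppose that $A(-S)$ has dimension
$\alpha\ge1$ and support $J$. Then $k\le|J|\le n-t-1$. The product $A(-S)\ast B$
consists of words of $C^\perp$ supported on $J$. By Lemma~\ref{growth},
\[
\min\{|J|,t+\alpha\}-1\le|J|-r_C(J)\le|J|-k+\gamma .
\]
Since $k>\gamma+1$, the minimum is $t+\alpha$. With $n-k=2t+\gamma$ we obtain
$\alpha\le2\gamma$. \qed

\medskip
\noindent\emph{Proof of Corollary~\ref{asym}.}
Put $\varepsilon=1-R-\delta$. We may assume
$\varepsilon<\min\{R,\delta\}/\kappa$. For large $n$, Theorem~\ref{main} gives
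curves over $\F_q$ of genus at most $(\varepsilon+o(1))n$ with at least
$(1-\kappa\varepsilon-o(1))n$ rational points. The number of points tends to
infinity, hence so does the genus. By the definition of $A(q)$ we get
$1-\kappa\varepsilon\le A(q)\varepsilon$. The last statement follows from
$A(q)\le\sqrt q-1$. \qed

\begin{remark}
The order bound for an order domain of any transcendence degree is a Feng-Rao
designed distance \cite[Sec.~4]{GMR}. So Corollary~\ref{asym} covers all order
domain codes, improved or not, as well as their subfield subcodes. It restricts
the designed distance only, and says nothing about the true minimum distance.
\end{remark}

\section{Points imposing few conditions on quadrics}\label{sec8}

Castelnuovo's lemma states that $n\ge2r+3$ points in linearly general position
in $\PP^r$ which impose only $2r+1$ conditions on quadrics lie on a rational
normal curve. Eisenbud and Harris \cite{EH} conjectured an extension to points
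in uniform position that impose $2r+1+\gamma$ conditions, for $\gamma$ up to
about $r$. If $n\ge2r+2\gamma+3$, such points should lie on a curve of degree at
most $r+\gamma$. We obtain this degree for $\gamma$ up to a constant fraction of
$r$. We need more points and must allow $O(\gamma+1)$ exceptions, so the
conjecture itself is not proved.

\begin{corollary}
There is an absolute constant $\kappa_1$ with the following property. Let $n$
points in linearly general position in $\PP^r(\K)$ impose at most $2r+1+\gamma$
conditions on quadrics, where $\gamma\geq0$, $r\ge\kappa_1(\gamma+1)$ and
$n\ge2r+\kappa_1(\gamma+1)$. Then all but $O(\gamma+1)$ of them lie on an
irreducible curve of degree at most $r+\gamma$ and geometric genus at most
$\gamma$.
\end{corollary}
\begin{proof}
The points are the columns of an MDS code $V$ of dimension $r+1$, and
$\dim V^2\le2r+1+\gamma$. By Lemma~\ref{growth}, $V^2$ has defect at most
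$\gamma+1$. A code and its dual have the same defect. So Theorem~\ref{triple}
applies with $\F=\K$, $A=(V^2)^\perp$, $B=C=V$, and $\gamma+1$ in place of
$\gamma$. It embeds $V$ in a space $\cL(G)$ with $\deg G\le r+O(\gamma+1)$, on a
curve of genus at most $\gamma$. Since $2\deg G<|T|$, evaluation is injective on
products. Let $e$ be the degree of $V$. Lemma~\ref{curves}(c) gives
$r+1+e\le2r+1+\gamma$, and by Lemma~\ref{curves}(a) the curve maps birationally
to its image in $\PP^r$.
\qed\end{proof}

\end{document}
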